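\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\title{An Optimal Stretch Lower Bound for Spanners\\ in Distributed Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

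\begin{document}
\maketitle

\begin{abstract}
In distributed sketching, each vertex of a graph sees its own neighborhood and sends one short message to a referee. Messages of polylogarithmic length suffice for connectivity and for cut and spectral sparsification. For distances, the best known protocol with such messages, due to Filtser, Kapralov, and Nouri (SODA'21), only achieves stretch $\Ot(n^{2/3})$, and its authors predicted that no protocol does better. The evidence so far concerns linear sketches of special forms, such as the random Gaussian projections of Assadi, Kapralov, and Yu (APPROX'23).

\smallskip

We confirm this prediction for \emph{all} protocols. If the vertices send $s$ bits each, computed in any way from their neighborhoods and shared randomness, then the stretch is at least $n^{2/3}/\mathrm{poly}(s,\log n)$. This holds on unweighted graphs, and already for estimating the distance between two fixed vertices. The optimal stretch for polylogarithmic messages is therefore $n^{2/3}$, up to polylogarithmic factors.
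\end{abstract}

\tableofcontents

\section{Introduction}

Many global properties of a graph can be recovered from short summaries of its neighborhoods. The \emph{distributed sketching} model~\cite{BMN11}, also called the simultaneous communication model or the one-round broadcast congested clique, makes this precise. There is one player per vertex, who knows the neighbors of that vertex. The players share a random string and simultaneously send one message each to a referee, who must answer a question about the graph.

Every edge is known to two players, and this overlap is the source of the model's power. Ahn, Guha, and McGregor~\cite{AGM12a} showed how to make the two contributions of an edge cancel, and obtained spanning forests from $O(\log^3 n)$-bit messages. Cut sparsifiers~\cite{AGM12b} and spectral sparsifiers~\cite{KLM14} can also be computed from polylogarithmic messages. The same overlap makes lower bounds difficult, since the players' inputs cannot be treated separately.

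\paragraph{Distributed sketching for spanners.}
We ask how well the referee can approximate distances.

\begin{definition}
A subgraph $H$ of $G$ is a \emph{$t$-spanner} if $\dist_H(u,v)\le t\cdot \dist_G(u,v)$ for all vertices $u,v$. The factor $t$ is the \emph{stretch}.
\end{definition}

Spanners with stretch $O(\log n)$ and $O(n)$ edges always exist, so the size of the output is no obstacle. Nevertheless, the best known protocol with polylogarithmic messages, by Filtser, Kapralov, and Nouri~\cite{FKN21}, has stretch $\Ot(n^{2/3})$. Its authors made two predictions. One is that linear sketches of near-linear size cannot improve the exponent $2/3$. The other is that no distributed sketching protocol with polylogarithmic messages can. They singled out the sharing of edges as the obstacle to proving the latter.

Assadi, Kapralov, and Yu~\cite{AKY23} proved a matching lower bound for sketches made of random Gaussian projections of the incidence matrix, when the referee is not told the Gaussians. Chen, Khanna, and Li~\cite{CKL22} proved one for linear sketches of neighborhoods that must handle real edge weights. Both proofs reduce to effective resistances, and both need linearity to get there. A general protocol is much less constrained. For example, vertices with overlapping neighborhoods can agree on a common neighbor and choose their sketches accordingly. For general protocols we know of no published lower bound that excludes even polylogarithmic stretch from polylogarithmic messages. \emph{Can arbitrary messages break the $n^{2/3}$ barrier?}

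\subsection{Our Contribution}

We show that they cannot.

\begin{mdframed}
\begin{result}\label{res:main}
Every distributed sketching protocol with $s$-bit messages that outputs a spanner with probability at least $2/3$ has stretch at least
\[
\frac{n^{2/3}}{(s\log n)^{O(1)}}.
\]
The same bound holds for estimating the distance between two fixed vertices.
\end{result}
\end{mdframed}

Together with~\cite{FKN21}, this determines the optimal stretch for polylogarithmic messages up to polylogarithmic factors. It also shows that stretch $n^{2/3-\Omega(1)}$ requires messages of $n^{\Omega(1)}$ bits. We make no assumption on the messages, the referee sees all of the shared randomness, and the hard graphs are simple and unweighted. Only the average message length needs to be bounded (Theorem~\ref{thm:main}). The result thus covers every linear sketch whose measurements have bounded precision and each involve the edges at one vertex.

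Two questions remain outside its scope. First, our dependence on $s$ is a large polynomial, so we do not match the tradeoff $\Ot((n/s)^{2/3})$ of~\cite{FKN21} for polynomially long messages. The bound of~\cite{AKY23} does match it, for their class of real-valued sketches. Second, we do not treat linear sketches whose measurements mix edges from all over the graph, which is an incomparable model.

\paragraph{Our techniques.}
As in~\cite{FKN21,AKY23,CKL22}, the hard graph is a chain of $d$ layers of width roughly $k=n^{1/3}$, with or without one edge $e^*$ between its ends. Against a linear sketch, one hides $e^*$ by sending a unit flow along the chain. Each layer offers about $k^2$ edges, so the flow has energy about $d/k^2$. We construct a substitute for this flow that works against arbitrary functions.

The first step is local. We surround a small set of vertices by a random gadget. The messages of the gadget then reveal essentially no more about a few given edges than what these vertices would send if those edges were their \emph{entire} neighborhoods. This frees us to reason about imaginary neighborhoods, including ones that contain an endpoint of $e^*$. We group the gadgets into clusters. Between almost any two clusters we find a \emph{swap}, which is a change of edges with the same effect as toggling $e^*$. Two swaps at the same cluster cancel with probability $0.99$.

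The second step applies swaps along a random route through the chain. A failure probability of $0.01$ per layer is far too large for a hybrid argument, so we weight the routes by their success and show that the total weight is concentrated. Two routes share a cluster in a given layer with probability about $1/k$. A plain second moment calculation would therefore only reach $d\approx k$, that is, stretch $\sqrt n$. To go further, each route picks an additional cluster in every layer, an \emph{auditor}, and gives it a complementary weight. This cancels the contribution of single clusters. The same auditors work with and without $e^*$, because a cluster cannot tell its left neighbors from its right ones. What is left comes from pairs of clusters and costs about $1/k^2$ per layer.

\paragraph{Related work.}
Lower bounds against arbitrary messages are known for spanning forests and connectivity~\cite{NY19,Yu21}, for their tiny-error versions~\cite{RT26}, for maximal matching and independent set~\cite{AKO20}, and for exact BFS trees~\cite{Rob23}. We borrow from~\cite{NY19,Yu21} the observation that a few vertices can say little about any one of their many exchangeable neighbors. Chen, Chen, and Yang~\cite{CCY26} recently proved a tight bound for linear sketches of weighted spectral sparsifiers. They move a hidden edge along a cycle of blocks by telescoping linear relations that involve one of its endpoints. Our imaginary neighborhoods play a similar role in the absence of linearity. Second moment calculations over random paths are standard in detection problems (see~\cite{ACHZ08}), and an auditor is a form of control variate.

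\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Logarithms are to base $2$, and $O(\cdot)$ hides absolute constants. We write $\TV$ for total variation distance, $\mathbb H$ for entropy, $\I$ for mutual information, and $|h|$ for the total mass of a measure $h$. A measure is \emph{dominated} by another if it is pointwise no larger.

We use three standard facts; see~\cite{CT06} for the first and~\cite{ES81} for the second. The third is proved in Appendix~\ref{app:background}.

\begin{fact}\label{fact:info}
If $X_1,\dots,X_t$ are independent given $Y$, then $\sum_j \I(X_j;M\mid Y)\le \mathbb H(M\mid Y)$. For any $X,Y,M$, the expected distance between the laws of $M$ given $(X,Y)$ and of $M$ given $Y$ is at most $\sqrt{\I(X;M\mid Y)}$.
\end{fact}

\begin{fact}[Hoeffding decomposition]\label{fact:hoeffding}
Fix finitely many independent random variables. Every square-integrable function $f$ of them is a sum $\sum_T f_T$ over subsets $T$ of the variables, where $f\mapsto f_T$ are mutually orthogonal projections. For every set $S$ of variables, $\E[f\mid S]=\sum_{T\subseteq S}f_T$.
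\end{fact}

\begin{fact}\label{fact:split}
Let $\psi$ be a function on $4$-tuples of distinct elements of a finite set, with $|\psi|\le D$ and average $a$. Split the set uniformly at random into two parts of prescribed sizes, both at least $k/2$. Let $a'$ be the average of $\psi$ over tuples whose first two entries lie in the first part and whose last two lie in the second. Then $\E(a'-a)^2=O(D^2/k)$.
\end{fact}

\section{Main Result}\label{sec:main}

We first define the model and state the theorem. We then describe the hard distribution and reduce the theorem to two lemmas, which are proved in the remaining sections.

\subsection{Distributed Sketches}

\begin{definition}
A \emph{distributed sketching protocol} on the vertex set $[n]$ consists of a shared random string and, for each value of this string, functions $f_v:2^{[n]}\to\{0,1\}^{s_v}$ for $v\in[n]$ and a referee. On input $G$, vertex $v$ sends $f_v(N_G(v))$. The referee computes an output from the string and the $n$ messages. The protocol has \emph{cost} $s$ if $\sum_v s_v\le ns$ for every value of the string.
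\end{definition}

\subsection{The Lower Bound}

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large and let $s,t\ge1$. Suppose that a protocol of cost $s$, on every $n$-vertex graph $G$, outputs a value in $[\dist_G(1,2),\,t\cdot\dist_G(1,2)]$ with probability at least $2/3$. Then
\[
t\ \ge\ \frac{n^{2/3}}{(s\log n)^{300}}.
\]
In particular, the same bound holds for protocols that output a $t$-spanner.
\end{theorem}

We have not tried to optimize the exponent $300$. Put $\lambda=s\log n$. We may assume $\lambda^{300}\le n^{2/3}$, as otherwise there is nothing to prove. Let $\eps=10^{-3}$, let $c_0$ be a sufficiently small absolute constant, and set
\[
R=\lceil 3\log n\rceil,\quad \delta=\frac{c_0}{R^2},\quad
w=\Big\lceil\frac{16s}{\delta^2}\Big\rceil,\quad
N=\Big\lceil\frac{8ws}{\delta^2}\Big\rceil,\quad
p=\frac{\eps^2}{4w^2},\quad k=\lfloor n^{1/3}\rfloor.
\]
Let $d$ be the least even integer that is at least $3n^{2/3}/\lambda^{300}$. Note that $w=O(\lambda^4)$, that $N$ and $1/p$ are $O(\lambda^8)$, and that $1/p$ is an integer.

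\subsection{A Hard Input Distribution}

We build a graph on \emph{positions} and assign vertex names, called \emph{labels}, to the positions at random. A \emph{slot} is a pair of positions that is an edge with probability $1/2$, independently of everything else. The \emph{state} of a set of slots records which of them are edges.

A \emph{gadget} is a set of positions with slots among them and a distinguished tuple of positions, its \emph{root}. The other positions are \emph{private} and never have neighbors outside the gadget. A \emph{pattern} is a set of slots between the root and a tuple of new positions, called a \emph{block}.

\begin{definition}\label{def:amp}
The \emph{amplification} $\cG^+$ of a gadget $\cG$ along a pattern $\Pi$ is the following gadget. Its root has the same size as that of $\cG$ and contains no slots. There are $N$ blocks $X_1,\dots,X_N$, each joined to the root according to $\Pi$. For each $j$, there are $N^2$ disjoint copies of $\cG$ whose roots are joined to $X_j$ according to $\Pi$.
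\end{definition}

We use three gadgets. In each of them, $P$ is a tuple of $w$ positions called \emph{ports}.
\begin{itemize}
\item $\cG_0$ has root $(P,g)$, where $g$ is a single position. It has the slots $P\times\{g\}$ and no private positions. The pattern $\Pi_0$ has a block $(P',g')$ with $|P'|=w$, and consists of the slots $P\times P'$ and $gg'$.
\item $\cG_1$ is the amplification of $\cG_0$ along $\Pi_0$. Its root is $(P,g)$.
\item Regard $\cG_1$ as a gadget with root $P$, so that $g$ is private. Let $\Pi_1$ join $P$ completely to a block of $2w$ positions. Then $\cG_2$, called a \emph{unit}, is the amplification of $\cG_1$ along $\Pi_1$.
\end{itemize}

A \emph{cluster} consists of a unit called the \emph{hub}, a copy of $\cG_1$ called the \emph{terminal}, and $2R$ \emph{outer units} indexed by $(b,r)\in\{0,1\}\times[R]$. We call $b$ the \emph{bank}. The ports of the hub are joined completely by slots to the ports of the terminal and of every outer unit. A cluster has $O(RwN^6)=O(\lambda^{53})$ positions.

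\begin{mdframed}
\textbf{The hard distribution in world $\theta\in\{0,1\}$.}
\begin{enumerate}[leftmargin=18pt]
\item Take layers $-1,0,\dots,d+2$ of $k$ clusters each. Two clusters are \emph{neighbors} if they lie in consecutive layers. Fix one cluster of layer $0$ as the \emph{source} and one of layer $d+1$ as the \emph{sink}.
\item Label the positions by a uniformly random injection into $\{3,\dots,n\}$. Let $u^*$ and $v^*$ be the labels of the position $g$ in the terminals of the source and the sink. Unused labels are isolated vertices.
\item Sample all slots inside the clusters.
\item For each pair $e$ of neighbors, independently sample a \emph{state} $x_e$ from the following distribution $\mu$. With probability $1-p$ it is $\bot$, and no edges are added. Otherwise it is a uniformly random tuple $(b,b',y^1,\dots,y^R)$ with $b,b'\in\{0,1\}$ and $y^r\in\{0,1\}^{w\times w}$. For each $r$, add the edges $y^r$ between the ports of unit $(b,r)$ of the cluster in the even layer and those of unit $(b',r)$ of the cluster in the odd layer.
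\item Add the edges $\{1,u^*\}$ and $\{2,v^*\}$. If $\theta=1$, also add $e^*=\{u^*,v^*\}$.
\end{enumerate}
\end{mdframed}

There are $(d+4)k\cdot O(\lambda^{53})=o(n)$ positions, so the labeling exists. Any three layers contain $O(n^{1/3}\lambda^{53})=o(\sqrt n)$ positions. The main lemma says that the messages barely depend on $\theta$.

\begin{lemma}\label{lem:main}
Fix any functions $f_v$ with $\sum_v s_v\le ns$. Let $\mathcal P_\theta$ be the law of all messages in world $\theta$, given the labeling. Then $\E\,\TV(\mathcal P_0,\mathcal P_1)\le 1/4$, where the expectation is over the labeling.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:main}]
In world $1$ we have $\dist(1,2)=3$. In world $0$, a path from $1$ to $2$ must cross all layers between the source and the sink, so $\dist(1,2)>d$. If $t<n^{2/3}/\lambda^{300}$ then $3t\le d$, and a correct output determines $\theta$. Choose $\theta$ uniformly. For every value of the shared string, Lemma~\ref{lem:main} bounds the probability of guessing $\theta$ by $\frac12+\frac18<\frac23$, a contradiction.
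\end{proof}

The hard graphs have at most $n^{4/3}$ edges. Padding with isolated vertices therefore shows that, on graphs with at most $m\le n^{4/3}$ edges, messages of $s$ bits each require stretch $\sqrt m/(s\log n)^{O(1)}$. For polylogarithmic $s$ this matches the $\Ot(\sqrt m)$ bound of~\cite{FKN21}.

\subsection{Proof Outline of Lemma~\ref{lem:main}}

For a cluster $U$, let $x_U$ list the states of the $2k$ pairs containing $U$. Let $M_U$ be the tuple of messages sent by its positions, and let $\Out_U(x_U)$ be the law of $M_U$ given the labeling and $x_U$. We write $\Out^\theta_U$ when the world matters, which happens only for the source and the sink. Given the labeling and all states $x_e$, the tuples $M_U$ are independent. The messages of vertices outside the clusters are determined by the labeling, and we ignore them.

\paragraph{Ingredient one: swaps between clusters.}
A \emph{swap} for a pair of neighbors and a choice of banks $(b,b')$ is a probability distribution on pairs $(\sigma,\sigma')$ of states with these banks, such that both marginals are dominated by $(8/p)\mu$. The \emph{parity} of a cluster is that of its layer.

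In Section~\ref{sec:clusters} we declare some clusters \emph{good} and assign swaps to some pairs. These choices depend only on $u^*$, $v^*$, and the labels and parities of the clusters concerned. A good cluster $U$ is \emph{sound} if it has a swap with every good neighbor for every choice of banks, and the following holds. Take two distinct good neighbors, in the same layer or not. Take $(\sigma_1,\sigma_1')$ and $(\sigma_2,\sigma_2')$ in the supports of swaps between them and $U$ that use different banks of $U$. Then
\begin{equation}\label{eq:sound}
\E_x\,\TV\big(\Out_U(\sigma_1',\sigma_2,x),\ \Out_U(\sigma_1,\sigma_2',x)\big)\le 0.01 .
\end{equation}
Here $x$ lists the remaining states at $U$, drawn from $\mu$. We require \eqref{eq:sound} also when any one or two of them are fixed to $\bot$. Observe that soundness does not depend on which neighbors of $U$ lie on which side.

\begin{lemma}\label{lem:swaps}
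With probability at least $0.99$ over the labeling, the following event $\cE$ holds.
\begin{enumerate}[label=$(\roman*)$]
\item Each of the layers $1,\dots,d$ has at least $k/2$ good clusters, and all of them are sound.
\item The source and the sink are good, and have swaps with all their good neighbors for all banks. If $U$ is one of them, $(\sigma,\sigma')$ is in the support of such a swap, and $x$ is as in \eqref{eq:sound}, then
\[
\E_x\,\TV\big(\Out^1_U(\sigma,x),\ \Out^0_U(\sigma',x)\big)\le0.01 .
\]
\end{enumerate}
\end{lemma}

\paragraph{Ingredient two: routing across the layers.}
Section~\ref{sec:routing} turns these local guarantees, each with constant error, into a global one.

\begin{lemma}\label{lem:routing}
We have
\[
\E\big[\one_\cE\cdot\TV(\mathcal P_0,\mathcal P_1)\big]\ \le\ 0.09+O\bigg(\sqrt{\frac1{p^4k}+\frac{d}{p^{14}k^2}}\bigg).
\]
\end{lemma}

\paragraph{Putting everything together.}
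Our parameters give $1/(p^4k)=o(1)$ and $d/(p^{14}k^2)=O(\lambda^{112-300})=o(1)$. The two lemmas thus yield $\E\,\TV(\mathcal P_0,\mathcal P_1)\le0.01+0.09+o(1)\le1/4$. This proves Lemma~\ref{lem:main}.

\section{From the Special Edge to Local Swaps}\label{sec:local}

In this section, labels are \emph{independent} and uniform in $\{3,\dots,n\}$, so they may repeat. A position with label $v$ whose neighbors carry the set of labels $S$ sends $f_v(S)$. A random label has a message of length at most $2s$ on average. This is the only way in which we use the cost of the protocol.

The \emph{output} of a labeled gadget is the tuple of messages of all its positions. Suppose that its root is joined to a labeled block by slots in state $y$. Suppose also that the root positions have further outside neighbors, whose labels are listed in a \emph{context} $c$. We write $\cG(y;c)$ for the law of the output over the internal slots, with the labels suppressed. We write $\cG(y)$ if the context is empty.

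\subsection{Amplification Removes the Context}

The next lemma says that the output of $\cG^+$ in any context can be simulated from the output of $\cG$ in the empty context.

\begin{lemma}\label{lem:amp}
Let $\cG^+$ be the amplification of $\cG$ along $\Pi$, where roots and blocks have at most $2w$ positions. Draw labels for $\cG^+$, for one more block $X_0$, and for the private positions of a copy of $\cG$ whose root is labeled like that of $\cG^+$. Let $y$ be a uniform state of $\Pi$ between the root and $X_0$. Let $c$ be a random context independent of all this, and let $Z\sim\cG(y)$. There are distributions $\Psi(Z)$, depending on $Z$, the labels, and $c$ but not on $y$, such that
\[
\E\,\TV\big(\cG^+(y;c),\ \Psi(Z)\big)\le\delta .
\]
\end{lemma}

\begin{proof}
Put $y_0=y$ and $Z_0=Z$. For $j\ge1$, let $y_j$ be the state of the slots between the root and $X_j$. Let $Z_j$ be the output, on $(X_j,y_j)$ alone, of an imaginary copy of $\cG$ with the same root labels, fresh private labels, and fresh internal slots. Write $\vec Z=(Z_0,\dots,Z_N)$. Let $m$ be the messages of the root of $\cG^+$. Let $O_j$ be the messages of $X_j$ and of the $N^2$ copies of $\cG$ attached to it. The output of $\cG^+$ is $O=(m,O_1,\dots,O_N)$. All information terms below are conditioned on the labels and on $c$.

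Given the root labels and $c$, the $N+1$ tuples formed by the labels of $X_j$, the state $y_j$, the labels of the $j$th imaginary copy, and $Z_j$ are independent and identically distributed. The messages $m$ are a symmetric function of these tuples. Moreover, the $y_j$ are independent given $\vec Z$ and the labels. By Fact~\ref{fact:info} and symmetry,
\[
\I(y_0;m\mid \vec Z)\le \frac{4ws}{N+1}.
\]

Now fix $j\ge1$. The block $X_j$ is joined to $N^2+1$ roots, namely those of its $N^2$ copies and the root of $\cG^+$. Associate the last one with the $j$th imaginary copy. Given the labels of $X_j$, these $N^2+1$ copies, with their labels, their states toward $X_j$, and their outputs, are independent and identically distributed. The messages of $X_j$ are a symmetric function of them. As before, given all $N^2+1$ outputs, these messages carry at most $4ws/(N^2+1)$ bits of information about $y_j$. The outputs of the $N^2$ real copies are independent of $(y_j,Z_j)$ given the labels. Hence
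\[
\I(y_j;O_j\mid Z_j)\le \frac{4ws}{N^2}.
\]

Given the labels, the pair $(y_0,Z_0)$ and the triples $(y_j,Z_j,O_j)$ are independent, and $m$ is a function of $y_0,\dots,y_N$ and $c$. Therefore
\begin{align*}
\I(y_0;O\mid Z_0)&\le \I(y_0;m\mid\vec Z)+\I(y_0;O_1,\dots,O_N\mid m,\vec Z)\\
&\le \I(y_0;m\mid\vec Z)+\I(y_0,\dots,y_N;O_1,\dots,O_N\mid\vec Z)\\
&=\I(y_0;m\mid\vec Z)+\sum_{j=1}^N\I(y_j;O_j\mid Z_j)\ \le\ \frac{8ws}{N}\ \le\ \delta^2 .
\end{align*}
The left side does not involve the fresh labels. Let $\Psi(Z)$ be the law of $O$ given $Z$, the labels, and $c$. Since $O$ and $Z$ are independent given $y$, the labels, and $c$, Fact~\ref{fact:info} gives the lemma.
\end{proof}

\subsection{Swaps Between Ports}

Let $u^*,v^*$ be two more independent labels. We will assign a parity to each tuple of ports. The \emph{ghost} of an even tuple is $u^*$, and the ghost of an odd tuple is $v^*$.

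For an even tuple $P$ and an odd tuple $P'$, consider the following imaginary graph. Take two copies of $\cG_0$, with roots labeled $(P,u^*)$ and $(P',v^*)$, and join them according to $\Pi_0$. Its slots form a complete bipartite graph between $P\cup\{v^*\}$ and $P'\cup\{u^*\}$. Let $\theta$ be the state of the slot $u^*v^*$, let $y$ be the state of $P\times P'$, and let $m$ be all $2w+2$ messages. Write $q_\theta$ for the law of $m$ given $\theta$ and the labels. Define
\[
h_{P,P'}(y,y')=\sum_m\min\{q_0(m),q_1(m)\}\cdot\Pr[y\mid m,\theta=1]\cdot\Pr[y'\mid m,\theta=0].
\]
We also denote this measure by $h_{P',P}$, without exchanging $y$ and $y'$. Its mass is $1-\TV(q_0,q_1)$, and both of its marginals are dominated by the uniform distribution. Informally, $y$ with the special edge looks like $y'$ without it.

\begin{lemma}\label{lem:ports}
Let $P',P''$ have the parity opposite to $P$. Let $c$ be a random context independent of the labels involved. With expectations taken over $c$ and all labels, including $u^*$ and $v^*$:
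\begin{enumerate}[label=$(\alph*)$]
\item $\E[1-|h_{P,P'}|]\le\delta$.
\item Label the root of $\cG_1$ by $P$ and its ghost, and the block of $\Pi_0$ by $P'$ and its ghost. Write a state of $\Pi_0$ as $(y,\theta)$. Then
\[
\E\sum_{y,y'}h_{P,P'}(y,y')\,\TV\big(\cG_1(y,1;c),\ \cG_1(y',0;c)\big)\le2\delta .
\]
\item Label the root of $\cG_2$ by $P$ and the block of $\Pi_1$ by $(P',P'')$. Then
\[
\E\sum h_{P,P'}(y_1,y_1')\,h_{P,P''}(y_2,y_2')\,\TV\big(\cG_2(y_1',y_2;c),\ \cG_2(y_1,y_2';c)\big)\le6\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The $(w+1)^2$ slots of the imaginary graph are independent, and they play symmetric roles once we average over the labels. By Fact~\ref{fact:info}, $\I(\theta;m\mid\text{labels})\le 2s(2w+2)/(w+1)^2\le4s/w$. Hence $\E\,\TV(q_0,q_1)\le2\sqrt{4s/w}\le\delta$.

$(b)$ The summand in the definition of $h_{P,P'}$ is a measure on triples $(y,y',m)$. Let $Z$ be the part of $m$ sent by $P$ and its ghost. Then $(y,Z)$ is dominated by the law of a uniform $y$ together with $Z\sim\cG_0(y,1)$. Likewise, $(y',Z)$ is dominated by the law of a uniform $y'$ together with $Z\sim\cG_0(y',0)$. Compare both $\cG_1(y,1;c)$ and $\cG_1(y',0;c)$ to the distribution $\Psi(Z)$ of Lemma~\ref{lem:amp}. That lemma averages over a uniform $\theta$, so the two errors sum to at most $2\delta$.

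$(c)$ Consider an imaginary copy of $\cG_1$ with ports $P$, in which $g$ is labeled by the ghost of $P$. Join $P$ to $P'$ by $y_1$ and to $P''$ by $y_2$, and let $\theta$ indicate whether $g$ sees the other ghost. Write $\cG_1(y_1,y_2,\theta)$ for the law of its output. Apply $(b)$ twice, once with $(P'',y_2)$ as the context and once with $(P',y_1)$ as the context. This is allowed because the marginals of $h$ are dominated by the uniform distribution. It compares $\cG_1(y_1,y_2,1)$ to each of $\cG_1(y_1',y_2,0)$ and $\cG_1(y_1,y_2',0)$, and gives
\[
\E\sum h_{P,P'}(y_1,y_1')\,h_{P,P''}(y_2,y_2')\,\TV\big(\cG_1(y_1',y_2,0),\ \cG_1(y_1,y_2',0)\big)\le4\delta .
\]
When $\theta=0$, the position $g$ has no outside neighbor, and its label is uniform and independent of the other labels. So this copy is distributed exactly like the copy of $\cG_1$, with $g$ private, that Lemma~\ref{lem:amp} uses to simulate $\cG_2$. For a state $Y$ of $\Pi_1$, let $\overline\Psi(Y)$ be the mixture of $\Psi(Z)$ over $Z\sim\cG_1(Y,0)$. By convexity, $\E\,\TV(\cG_2(Y;c),\overline\Psi(Y))\le\delta$ for uniform $Y$. Given the labels, each of $(y_1',y_2)$ and $(y_1,y_2')$ is dominated by the uniform distribution. Finally, applying $\Psi$ does not increase distances. The triangle inequality gives $\delta+4\delta+\delta$.
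\end{proof}

Part $(c)$ is the key statement. The two swaps cancel at a real unit, although that unit sees neither endpoint of $e^*$.

\section{Swaps Between Clusters}\label{sec:clusters}

We now prove Lemma~\ref{lem:swaps}. We keep the labels independent until the last paragraph. In a cluster, the ports of the terminal and of the outer units get the parity of the cluster, and the ports of the hub get the opposite parity. Thus $h$ is defined for any two tuples of ports that may be joined in the hard graph.

\paragraph{Good clusters.}
Consider an outer unit with ports $P$, a hub with ports $Q$, and a further tuple $P'$ of the parity opposite to $P$. For states $y,y'$ of $P\times P'$ and a context $c$ of the outer unit, let
\[
\loss(y,y';c)=\sum_{\alpha,\alpha'}h_{P,Q}(\alpha,\alpha')\,\TV\big(\cG_2(y',\alpha;c),\ \cG_2(y,\alpha';c)\big)\ \in[0,1].
\]
The \emph{reference context} consists of $2k-1$ tuples of $w$ fresh labels. Each of them is independently joined to $P$, with probability $p/2$, by slots in a uniform state. Let $\overline{\loss}(y,y')$ be the mean loss over this context. The outer unit and $P'$ are \emph{bad for $Q$} if $|h_{P,P'}|<3/4$, or if the pairs with $\overline\loss(y,y')>\eps$ have mass more than $1/8$ under $h_{P,P'}$.

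For two of the $2R+1$ tuples $P,\tilde P$ joined to the hub, the \emph{hub loss} is
\[
\sum h_{Q,P}(\alpha,\alpha')\,h_{Q,\tilde P}(\beta,\beta')\ \E_c\,\TV\big(\cG_2(\alpha,\beta';c),\ \cG_2(\alpha',\beta;c)\big),
\]
where $\cG_2$ is the hub and $c$ consists of the other $2R-1$ tuples, joined to it in uniform states. A cluster is \emph{good} if:
\begin{description}
\item[(G1)] $|h_{Q,P}|\ge1-\eps$ for all $2R+1$ tuples $P$, and every hub loss is at most $\eps$;
\item[(G2)] a freshly labeled outer unit and a fresh tuple $P'$ are bad for $Q$ with probability at most $1/4$.
\end{description}
These conditions involve no label of the terminal other than its ports, so they treat the source and the sink like any other cluster.

By Lemma~\ref{lem:ports}$(a),(c)$ and Markov's inequality, a cluster fails to be good with probability $O(R^2\delta/\eps)$. We choose $c_0$ so that this is at most $10^{-6}$. Call $(u^*,v^*)$ \emph{typical} if, conditioned on it, this probability is at most $10^{-3}$ for both parities. The pair is atypical with probability at most $2\cdot10^{-3}$. Given a typical pair, a layer has fewer than $k/2$ good clusters with probability $e^{-\Omega(k)}$.

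For the source and the sink we need one more condition. Their \emph{terminal loss} is the sum in Lemma~\ref{lem:ports}$(b)$ for their terminal, with $P'=Q$ and with the context consisting of the edge from $g$ to vertex $1$ or $2$. Each terminal loss exceeds $\eps$ with probability at most $2\delta/\eps=o(1)$.

\paragraph{The swaps.}
Fix two neighbors and banks $(b,b')$. For $r\in[R]$, let $h^r$ be the measure $h$ between the ports of their units $(b,r)$ and $(b',r)$. A pair $(y,y')$ is \emph{clean} if $\overline\loss(y,y')\le\eps$ at both units. The index $r$ is \emph{usable} if the clean pairs have mass at least $1/2$ under $h^r$.

Condition on $u^*,v^*$ and on the ports of both hubs, and suppose that both satisfy (G2). An index is usable unless it is bad for one of the two hubs, so it is usable with probability at least $1/2$. Different indices involve disjoint labels. Hence the probability that both clusters are good and no index is usable is at most $2^{-R}\le n^{-3}$.

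If some index is usable, take the least one, $r$, and define the swap as follows. Draw $(y,y')$ from $h^r$ restricted to clean pairs and normalized. Use $y$ as the $r$th matrix of $\sigma$, and $y'$ as the $r$th matrix of $\sigma'$. Draw the other $R-1$ matrices uniformly, and use the same ones in $\sigma$ and $\sigma'$. Both marginals are dominated by $(8/p)\mu$, as required.

\paragraph{Actual contexts.}
Cleanliness refers to fresh labels, whereas a unit takes its context from the two adjacent layers. Since $p$ is small, the difference is negligible for all units simultaneously.

\begin{claim}\label{cl:context}
Fix a cluster $U$ in layers $0,\dots,d+1$, an outer unit of $U$, a tuple $P'$ of outer ports of a neighbor, and states $y,y'$. Let $\widehat\loss(y,y')$ be the mean loss, given all labels, when the other $2k-1$ pairs at $U$ have random states. Then
\[
\Pr\big[\widehat\loss(y,y')>\overline\loss(y,y')+\eps\big]\le e^{-2\eps^2/p}=e^{-8w^2}.
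\]
\end{claim}

\begin{proof}
Condition on $u^*$, $v^*$, and the labels of $U$ and $P'$. Color the other $2k-1$ neighbors independently and uniformly with $1/p$ colors. Let $\ell_j$ be the mean loss when exactly the neighbors of color $j$ have states other than $\bot$. Each color class contains each neighbor independently with probability $p$. So $\widehat\loss$ is the expectation of $p\sum_j\ell_j$ over the coloring, and $\overline\loss$ is its expectation over both the coloring and the neighbors' labels. Given the coloring, the $\ell_j\in[0,1]$ depend on disjoint labels and are independent. By Jensen's inequality over the coloring and Hoeffding's lemma~\cite{Hoe63}, for all $\tau>0$,
\[
\E\exp\big(\tau(\widehat\loss-\overline\loss)\big)\le\E\exp\Big(\tau p\sum_j\big(\ell_j-\E[\ell_j\mid\text{coloring}]\big)\Big)\le e^{\tau^2p/8}.
\]
Markov's inequality with $\tau=4\eps/p$ finishes the proof.
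\end{proof}

There are at most $n^2\,2^{2w^2}$ choices in Claim~\ref{cl:context}, and $w\ge\log n$. So with probability $1-o(1)$, every clean pair has $\widehat\loss\le2\eps$ at both of its units.

\paragraph{Soundness.}
Assume that none of the failures above occurs. We verify \eqref{eq:sound} for a good cluster $U$. The two swaps act on two outer units of different banks, through clean pairs $(y_1,y_1')$ and $(y_2,y_2')$. Let $P_1,P_2$ be the ports of these units. Draw $(\alpha,\alpha')$ from $h_{P_1,Q}$ and $(\beta,\beta')$ from $h_{P_2,Q}$. Give the slots $P_1\times Q$ and $P_2\times Q$ the states $(\alpha,\beta')$ in the first distribution of \eqref{eq:sound} and $(\alpha',\beta)$ in the second. Give the other slots between the hub and the rest of $U$ equal states. By (G1) this measure has mass at least $1-2\eps$. Its marginals are dominated by the uniform distribution, so it extends to a coupling.

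Given these states, the gadgets of $U$ have independent outputs. Only three of them see a difference:
\[
\text{first unit: }(y_1',\alpha)\to(y_1,\alpha'),\qquad
\text{hub: }(\alpha,\beta')\to(\alpha',\beta),\qquad
\text{second unit: }(y_2,\beta')\to(y_2',\beta).
\]
The hub contributes a hub loss, which is at most $\eps$. Each outer unit contributes its loss. To that unit, the pair carrying the other swap looks like $\bot$, because it uses the other bank. So the unit's context is the one in Claim~\ref{cl:context}, conditioned on at most three states being $\bot$. Its mean loss is therefore at most $2\eps/(1-p)^3\le3\eps$. The total is at most $2\eps+\eps+6\eps<0.01$.

For the source and the sink, use the terminal in place of the first unit. It sees $(\alpha,\theta=1)\to(\alpha',\theta=0)$ and contributes the terminal loss. The hub and the second unit are as before. This proves item $(ii)$ of the lemma.

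Finally, we return to injective labels. Each failure event in our union bounds depends on $u^*,v^*$ and at most three layers, hence on $o(\sqrt n)$ labels. That many independent labels are distinct with probability at least $1/2$, so passing to an injection at most doubles the probability of each event. The total failure probability is at most $2(2\cdot10^{-3}+2\cdot10^{-6})+o(1)\le0.01$. This proves Lemma~\ref{lem:swaps}. \qed

\section{Routing Across the Layers}\label{sec:routing}

In this section we prove Lemma~\ref{lem:routing}. Fix a labeling in $\cE$ and a world $\theta$. Let $k_i\ge k/2$ be the number of good clusters in layer $i$. \emph{Cut $i$} is the set of pairs between layers $i$ and $i+1$. The messages $M_U$ are a function of $x_U$ and of an independent variable $\rho_U$, the state of the slots inside $U$. We say that $\rho_U$ and the entries of $x_U$ are \emph{attached} to $U$, and denote them collectively by $\mathrm{st}(U)$.

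\subsection{Weighted Routes}

A \emph{route} $\pi$ consists of the following independent uniform choices:
\begin{itemize}
\item for $1\le i\le d$, two distinct good clusters of layer $i$, the \emph{carrier} $v_i$ and the \emph{auditor} $z_i$;
\item bits $b_0,\dots,b_{d+1}$ and seeds $\zeta_0,\dots,\zeta_d\in[0,1]$.
\end{itemize}
The carriers $v_0$ and $v_{d+1}$ are the source and the sink, and their layers have no auditor. \emph{Frame $i$} consists of $v_i$, $z_i$, and $b_i$. \emph{Link $i$} is the set of at most four pairs between the clusters of frames $i$ and $i+1$. It contains $e_i=v_iv_{i+1}$.

Let $H_i$ be the swap on $e_i$ for bank $b_i$ of $v_i$ and bank $1-b_{i+1}$ of $v_{i+1}$, with its two coordinates exchanged if $i$ is odd. We read the first coordinate of $H_i$ as a state in world $1$ and the second as a state in world $0$. Let $\omega_i$ be the density, with respect to $\mu$, of the marginal that belongs to world $\theta$. When $\omega_i(x_{e_i})>0$, use $\zeta_i$ to draw the other coordinate $\tilde x_{e_i}$ from its conditional law. On all other pairs put $\tilde x_e=x_e$. Define
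\[
J_i=\omega_i(x_{e_i})\prod_{e\in\text{link }i,\ e\ne e_i}\frac{\one[x_e=\bot]}{1-p},
\qquad
W_i=\min\bigg\{1,\ \frac{\Out^{1-\theta}_{v_i}(\tilde x_{v_i})[M_{v_i}]}{\Out^{\theta}_{v_i}(x_{v_i})[M_{v_i}]}\bigg\},
\]
where $\Out(\cdot)[M]$ denotes the probability of $M$. Put $J_{-1}=J_{d+1}=1$.

In Section~\ref{sec:auditors} we give each good cluster $z$ in layers $1,\dots,d$ a function $A_z(x_z,M_z)\in[0,2]$ that does not depend on $\theta$. Its mean is at least $1/2$, even conditioned on any four or fewer states at $z$ being $\bot$. Set
\[
\varphi_i=\frac{W_i}{\E[W_i\mid\pi,\text{ links }i-1,i]}\cdot\frac{A_{z_i}}{\E[A_{z_i}\mid\pi,\text{ links }i-1,i]} .
\]
The second factor is omitted for $i\in\{0,d+1\}$, and $\varphi_i=1$ if $J_{i-1}J_i=0$. The first denominator is one minus an expected distance of the kind bounded in Lemma~\ref{lem:swaps}. Indeed, the swaps at a carrier use different banks and have opposite orientations, while cuts $0$ and $d$ are both even. So this denominator is at least $0.99$, and
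\[
0\le J_i\le 9/p,\qquad 0\le\varphi_i\le5,\qquad J_i\varphi_i\le B:=45/p .
\]
Our parameters ensure that $B^6=o(k)$.

We will repeatedly use the following \emph{averaging property}. Given $\pi$, the $J_i$ depend on disjoint links and have mean $1$. Apart from links $i-1$ and $i$, the factor $\varphi_i$ depends only on the other variables attached to $v_i$ and $z_i$. No other factor depends on these variables, and integrating them out replaces $\varphi_i$ by $1$. In particular, both
\[
L^\theta=\E_\pi\Big[\prod_{i=0}^dJ_i\prod_{i=0}^{d+1}\varphi_i\Big]
\qquad\text{and}\qquad
L=\E_\pi\Big[\prod_{i=0}^dJ_i\prod_{i=1}^{d}\varphi_i\Big]
\]
have mean $1$. Both are defined in the current world $\theta$.

\begin{lemma}\label{lem:identity}
For every function $T$ of the messages, $\E_{\theta=1}[L^1T]=\E_{\theta=0}[L^0T]$.
\end{lemma}

\begin{proof}
Fix the frames. Write $(x^1,x^0)=(x,\tilde x)$ in world $1$ and $(x^1,x^0)=(\tilde x,x)$ in world $0$. Expand either expectation as a sum over $(x^1,x^0,M)$. The pair $e_i$ contributes $H_i(x^1_{e_i},x^0_{e_i})$. A carrier $v$ contributes
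\[
\min\big\{\Out^1_v(x^1_v)[M_v],\ \Out^0_v(x^0_v)[M_v]\big\},
\]
divided by the sum of this expression over $M_v$, averaged over the states at $v$ outside the links. These factors are the same in both worlds. All other factors involve only pairs on which $x^1$ and $x^0$ agree and clusters that are not carriers, so they are also the same.
\end{proof}

It remains to show that the weights are close to $1$. For a good cluster $z$ in layer $i\in[d]$, its direct effect on $L$ is described by
\[
\Gamma_z=\E\big[J_{i-1}\varphi_iJ_i\ \big|\ v_i=z,\ \mathrm{st}(z)\big]+\E\big[J_{i-1}\varphi_iJ_i\ \big|\ z_i=z,\ \mathrm{st}(z)\big],
\]
where the expectations also average over the route. Note that $\E\,\Gamma_z=2$ and $\Gamma_z=O(B^2)$. Let $\gamma_i$ be the average of $\Var(\Gamma_z)$ over the good clusters of layer $i$, and put $\gamma_i=0$ for $i\notin[d]$.

\begin{lemma}\label{lem:auditors}
The functions $A_z$ can be chosen so that, in both worlds and for $2\le i\le d-1$, we have $\E[\one_\cE\,\gamma_i]=O(B^4/k)$, where the expectation is over the labeling.
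\end{lemma}

\begin{lemma}\label{lem:conc}
For every labeling in $\cE$ we have $\E|L-1|=O(\sqrt\kappa)$, where
\[
\kappa=\frac1k\sum_{i=1}^d\gamma_i+\frac{(d+1)B^{14}}{k^2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:routing}]
We have $L^\theta\le L/0.99^2$, and both sides of the comparison, $L^\theta$ and $L$, have mean $1$. Hence
\[
\E|L^\theta-L|=2\,\E(L^\theta-L)_+\le2(0.99^{-2}-1)<0.045 .
\]
Lemma~\ref{lem:identity}, applied to indicator functions, gives
\[
\TV(\mathcal P_0,\mathcal P_1)\le\E_{\theta=0}|L^0-1|+\E_{\theta=1}|L^1-1| .
\]
By Lemma~\ref{lem:auditors} and the trivial bound $\gamma_1,\gamma_d=O(B^4)$, in each world $\E[\one_\cE\,\kappa]=O(B^4/k+dB^{14}/k^2)$. Lemma~\ref{lem:conc} and Jensen's inequality complete the proof.
\end{proof}

\subsection{Auditors Cancel the Effect of Single Clusters}\label{sec:auditors}

\begin{proof}[Proof of Lemma~\ref{lem:auditors}]
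In layers $1$ and $d$, put $A_z=1$. Now let $z$ be a sound cluster in a layer $2\le i\le d-1$, with at least $k/2$ good neighbors on each side.

\paragraph{Defining $A_z$.}
Let $(u,\bar u,u',\bar u')$ be any tuple of distinct good neighbors of $z$, regardless of their layers. Choose banks for the pairs $zu$ and $zu'$ uniformly, subject to the two banks of $z$ being different. Let $\omega$ be the density of the first marginal of the swap on $zu$, and let $\omega'$ be the density of the second marginal of the swap on $zu'$. Put
\[
J=\omega(x_{zu})\,\omega'(x_{zu'})\,\frac{\one[x_{z\bar u}=x_{z\bar u'}=\bot]}{(1-p)^2}.
\]
Obtain $\tilde x_z$ by replacing $x_{zu}$ and $x_{zu'}$ with the other coordinates of these swaps, using two seeds. Define $W$ from $x_z$, $\tilde x_z$, and $M_z$ in the same way as $W_i$. Let $K$ be the mean of $W$ given the banks, the seeds, and the four states. By soundness, $K\ge0.99$ whenever $J>0$. Define
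\[
\psi(u,\bar u,u',\bar u')=\E_{\text{banks, seeds}}[J\cdot W/K].
\]
This is a function of $(x_z,M_z)$ with mean $1$ and with values in $[0,O(B^2)]$. Let $a_z$ be the average of $\psi$ over all tuples, and set
\[
A_z=2-\min\{a_z,2\}.
\]

The truncation has little effect. Let $\bar J$ be the average of $J$ over tuples and banks. It has mean $1$. It has variance $O(B^4/k)$, because disjoint tuples give independent terms. Since $a_z\le\bar J/0.99$, we have $(a_z-2)_+\le2|\bar J-1|$. Hence
\begin{equation}\label{eq:trunc}
\E(a_z+A_z-2)^2=O(B^4/k)\qquad\text{and}\qquad|\E A_z-1|=O(B^2/\sqrt k)=o(1).
\end{equation}
Conditioning on at most four states being $\bot$ changes the mean of $A_z$ by at most $8p$. So all such conditional means are at least $1/2$, as promised.

\paragraph{The carrier term.}
In the first term of $\Gamma_z$, the factors belonging to $z_i$ average to $1$. What remains is the average $a'_z$ of $\psi$ over tuples with $u,\bar u$ on one side of $z$ and $u',\bar u'$ on the other. Which side is which depends on $\theta$ and on the parity of $i$.

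We now use the randomness of the labeling. Condition on $u^*$, $v^*$, the labels of $z$, and $\rho_z$. Condition also on the \emph{unordered} collection of the $2k$ labeled neighbors of $z$, each with the state of its pair, and on the number of good ones on each side. This determines $M_z$, whether $z$ is sound, the function $\psi$, and $a_z$. The clusters of layers $i-1$ and $i+1$ are exchangeable and have the same parity. So the good neighbors are still split uniformly at random between the two sides. By Fact~\ref{fact:split}, in either world,
\begin{equation}\label{eq:carrier}
\E(a_z'-a_z)^2=O(B^4/k).
\end{equation}

\paragraph{The auditor term.}
In the second term of $\Gamma_z$, the factors belonging to $v_i$ average to $1$. What remains is $A_z\xi$, where
\[
\xi=\operatorname*{avg}_{D}\ \frac{\one[x_D=\bot]}{(1-p)^4}\cdot\frac1{\E[A_z\mid x_D=\bot]} .
\]
Here $D$ ranges over sets of four pairs joining $z$ to two good neighbors on each side, and $x_D=\bot$ means that all four states are $\bot$. The average of the first fraction has mean $1$ and variance $O(1/k)$, again because disjoint sets give independent terms.

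For the second fraction, Fact~\ref{fact:hoeffding} shows that $\sum_D\Var(\E[A_z\mid x_D])\le\Var(A_z)\le1$ over any family of disjoint sets $D$. Take a uniformly random family of $\lfloor k/4\rfloor$ disjoint sets. Since $\Pr[x_D=\bot]\ge1/2$, we get
\[
\operatorname*{avg}_D\big(\E[A_z\mid x_D=\bot]-\E A_z\big)^2=O(1/k).
\]
Together with \eqref{eq:trunc}, and since all denominators are at least $1/2$, this yields $\E(\xi-1)^2=O(B^4/k)$.

Finally,
\[
\Gamma_z-2=(a_z'-a_z)+(a_z+A_z-2)+A_z(\xi-1).
\]
By \eqref{eq:trunc} and \eqref{eq:carrier}, its square has expectation $O(B^4/k)$ over the labeling and $\mathrm{st}(z)$, restricted to the event that $z$ is sound and has at least $k/2$ good neighbors on each side. On $\cE$, this event holds for every good cluster of layer $i$. Summing over the $k$ clusters of the layer and using $k_i\ge k/2$ proves the lemma.
\end{proof}

\subsection{Concentration of the Total Weight}

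We first isolate the source of the factor $1/k^2$.

\begin{claim}\label{cl:cover}
Consider independent variables, each attached to one or two clusters. Let $\pi$ be independent of them, and let it determine a set $\cS$ of clusters with $\Pr[z\in\cS]\le q$ and $\Pr[z,z'\in\cS]\le q^2$ for all $z\ne z'$. Let $|\Phi_\pi|\le D$ depend only on variables attached to $\cS$, and put $\Phi=\E_\pi\Phi_\pi$. Then $\Var(\Phi)\le2qD^2$. Moreover,
\[
\Phi=\E\Phi+\sum_z\Phi^{(z)}+\mathcal R,\qquad
\Phi^{(z)}=\E_\pi\Big[\one[z\in\cS]\big(\E[\Phi_\pi\mid\pi,\mathrm{st}(z)]-\E[\Phi_\pi\mid\pi]\big)\Big],
\]
where $\E\mathcal R^2\le4q^2D^2$.
\end{claim}

\begin{proof}
Decompose each $\Phi_\pi$ using Fact~\ref{fact:hoeffding}. Its component $\Phi_{\pi,T}$ vanishes unless $\cS$ \emph{covers} $T$, meaning that every variable of $T$ is attached to $\cS$. For fixed $T\ne\emptyset$ this has probability at most $2q$. By Cauchy--Schwarz, $\|\E_\pi\Phi_{\pi,T}\|_2^2\le2q\,\E_\pi\|\Phi_{\pi,T}\|_2^2$. Summing over $T$ bounds the variance.

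The component of $\mathcal R$ on $T\ne\emptyset$ is $\E_\pi[(1-\nu_T)\Phi_{\pi,T}]$, where $\nu_T\in\{0,1,2\}$ counts the $z\in\cS$ with $T\subseteq\mathrm{st}(z)$. We show that $\cS$ covers $T$ with $\nu_T\ne1$ only if $\cS$ contains one of at most four pairs of clusters determined by $T$. If $\nu_T=2$, then $\cS$ contains both clusters to which the first variable of $T$ is attached. If $\nu_T=0$, then $\cS$ contains one of the at most two clusters $z$ to which that variable is attached. It also contains one of the at most two clusters attached to the first variable of $T\setminus\mathrm{st}(z)$. The event thus has probability at most $4q^2$, and Cauchy--Schwarz applies as before.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Put $Y_0=J_0$, put $Y_i=J_i\varphi_i$ for $1\le i\le d$, and put $Y_i=1$ otherwise. Let $Z_j=\E_\pi\prod_{i\le j}Y_i$, so that $L=Z_d$. For $0\le j\le d$, let $\cF_j$ be generated by the states of cuts $0,\dots,j$ and the variables $\rho_U$ in layers $1,\dots,j$. For $j<0$, let $\cF_j$ be trivial. Consider the martingale $L_j=\E[L\mid\cF_j]$. By the averaging property,
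\[
L_j=\E[Z_{j+1}\mid\cF_j],
\]
and $L_j=Z_j=1$ for $j<0$.

\paragraph{Restricting to a window.}
The factor $Y_i$ depends on the route only through frames $i-1,i,i+1$ and seeds $\zeta_{i-1},\zeta_i$. For $a<j$ we can therefore write
\[
Z_j=\E_\pi\Big[F_a\prod_{a<i\le j}Y_i\Big],
\]
where $F_a$ is the average of $\prod_{i\le a}Y_i$ over the frames and seeds of index less than $a$. Given $\pi$, the quantity $F_a$ is $\cF_a$-measurable. Bounding $Y_{a-1}Y_a$ by $B^2$ shows that $0\le F_a\le B^2Z_{a-2}$.

Conditioned on $\cF_a$, we may apply Claim~\ref{cl:cover} to $Z_j$ and the variables that are not yet revealed, with $q=4/k$ and $D=B^{j-a+2}Z_{a-2}$. The set $\cS$ consists of the clusters in the frames $i\in[d]$ with $a<i\le\max\{j,1\}$. (Every pair of link $0$ is attached to frame $1$.) With $a=j-1$, the variance bound gives
\begin{equation}\label{eq:Z}
\E Z_j^2\le\E L_{j-1}^2+\frac{8B^6}k\,\E Z_{j-3}^2\qquad(0\le j\le d).
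\end{equation}

\paragraph{The increments.}
For $0\le j\le d$, let
\[
\Delta_j=L_j-L_{j-1}=\E[Z_{j+1}\mid\cF_j]-\E[Z_{j+1}\mid\cF_{j-1}].
\]
Apply the decomposition in Claim~\ref{cl:cover} to $\Phi=Z_{j+1}$, with $a=j-4$ and $D=B^7Z_{j-6}$. The terms $\Phi^{(z)}$ for $z$ in layers up to $j-1$ are $\cF_{j-1}$-measurable and do not contribute to $\Delta_j$.

Let $z$ be a good cluster in a layer $i\in\{j,j+1\}\cap[d]$, and fix a route whose frame $i$ contains $z$. Condition on $\cF_a$ and $\mathrm{st}(z)$. By the averaging property, we can integrate out every $\varphi_l$ with $l\ge a+2$ and $l\ne i$. After that, we can integrate out every $J_l$ with $l\ge a+2$ and $l\notin\{i-1,i\}$. This leaves
\[
\E\Big[\prod_{l\le a+1}Y_l\ \Big|\ \pi,\cF_a\Big]\cdot\E\big[J_{i-1}\varphi_iJ_i\ \big|\ \pi,\mathrm{st}(z)\big].
\]
The first factor involves only frames and seeds of index at most $a+2$, and its average over them is $L_a$. The second involves only those of index at least $i-1\ge a+3$. So the two factors are independent under $\pi$, and
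\[
\Phi^{(z)}=\frac{L_a}{k_i}\,(\Gamma_z-2).
\]
Within a layer, the $\Gamma_z$ are independent of each other and of $\cF_a$. Hence the sum of $\Phi^{(z)}$ over layer $i$ has second moment $\gamma_i\,\E L_a^2/k_i$. The map from $Z_{j+1}$ to $\Delta_j$ is an orthogonal projection, so
\begin{equation}\label{eq:inc}
\E\Delta_j^2\le3\bigg(\frac{2(\gamma_j+\gamma_{j+1})}k\,\E L_{j-4}^2+\frac{64B^{14}}{k^2}\,\E Z_{j-6}^2\bigg).
\end{equation}

\paragraph{Closing the recursion.}
We may assume $\kappa\le1/768$, since $\E|L-1|\le2$ always holds. We show by induction on $j$ that $\E L_j^2\le2$ and $\E Z_j^2\le4$. The bound on $Z_j$ follows from \eqref{eq:Z}, because $B^6=o(k)$. For $L_j$, the increments are orthogonal, so \eqref{eq:inc} gives
\[
\E L_j^2=1+\sum_{l=0}^j\E\Delta_l^2\le1+768\kappa\le2 .
\]
At $j=d$, the same calculation gives $\E(L-1)^2\le768\kappa$, and the lemma follows.
\end{proof}

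\appendix
\section{Background}\label{app:background}

\begin{proof}[Proof of Fact~\ref{fact:split}]
Sample the split, and then sample two independent tuples $\tau,\tau'$ of the kind averaged in $a'$. Then
\[
\E(a'-a)^2=\E\big[(\psi(\tau)-a)(\psi(\tau')-a)\big].
\]
The two tuples are disjoint with probability $1-O(1/k)$. Conditioned on this event, they form a uniformly random $8$-tuple of distinct elements, by symmetry. Two independent uniform $4$-tuples of distinct elements of the whole set have the same two properties. So the two joint laws are within distance $O(1/k)$ of each other. Under the second law the expectation is $0$, and the integrand is at most $4D^2$ in absolute value.
\end{proof}

\end{document}
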